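# Optimal smoothing in $BV^s$ for multidimensional scalar conservation laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every bounded entropy solution of a multidimensional scalar conservation law with a smooth nonlinear flux is a Hölder function of a locally $BV$ function. Let $d_F$ be the nonlinearity index of the flux. Every Hölder exponent $s<1/d_F$ is reached for all fluxes in two space dimensions, and in any dimension when $d_F\le5$. The threshold $1/d_F$ is optimal. The proof has two parts: (a) an induction on scales driven by Kruzhkov's inequality, and (b) a concave potential which limits the splitting of shocks into smaller ones.

## 1 Introduction

We consider entropy solutions of
$$\partial_tu+\operatorname{div}_xF(u)=0,\qquad x\in\mathbb R^m,\tag{1.1}$$
with $F\in C^\infty$ and, after a normalization, $|u|\le1$. Following Junca [11], let $d_F$ be the least $d$ such that $F''(v),\dots,F^{(d+1)}(v)$ span $\mathbb R^m$ for all $v\in[-1,1]$. The flux is *nonlinear* if $d_F<\infty$, and *genuinely nonlinear* if $d_F=m$.

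In one dimension, bounded data are regularized to $BV$ when $d_F=1$, by Lax and Oleĭnik [13, 16]. In general they are regularized to $BV^{1/d_F}$, by Bourdarias, Gisclon and Junca [1] for convex fluxes and by Marconi [15] without convexity.

In several dimensions, Lions, Perthame and Tadmor [14] obtained $W^{s,1}_{loc}$ regularity for $s<1/(2d_F+1)$ and conjectured it for $s<1/d_F$. Tadmor and Tao [18] reached $s<1/(d_F+2)$ under a further condition on the symbol; see also [10]. Oscillating solutions show that $1/d_F$ cannot be exceeded [4, 6, 11]. Solutions have a rectifiable jump set [7] and are continuous outside it [17].

Ghoshal, Guelmame, Jana and Junca [9] defined $BV^s$ in several variables. For odd $d_F$ they built solutions that never belong to $BV^s_{loc}$ when $s>1/d_F$. Their work leaves the converse question:

> **(Q)** *Does every bounded entropy solution of (1.1) belong to $BV^s_{loc}$ for all $s<1/d_F$?*

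This asks for more than the Sobolev conjecture. The indicator of a set can lie in $W^{s,1}$ for all $s<1$ without having finite perimeter, and then it lies in no $BV^s$. One must bound the area of the shocks of each strength, with no loss at small length scales. Entropy dissipation alone misses the exponent by two, since a shock of strength $\sigma$ may dissipate only $\sigma^{d_F+2}$ per unit area.

We obtain the following.

- The answer to (Q) is yes for **every nonlinear flux in two space dimensions**.
- It is yes **in any dimension if $d_F\le5$**. This covers genuinely nonlinear fluxes for $m\le5$. It also covers generic fluxes for $m\le4$, because $d_F\le m+1$ when $\det(F'',\dots,F^{(m+1)})$ has only simple zeros.
- In the remaining cases, $u\in BV^s_{loc}$ for $s<1/(d_F+2)$.

The regularity holds in space-time, hence at almost every time. We do not decide (Q) when $m\ge3$ and $d_F\ge6$. We make no claim about exceptional times or the endpoint $s=1/d_F$.

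Section 2 reduces $BV^s$ regularity to uniform approximation by $BV$ functions, and Section 3 states the results. Section 4 counts oscillations up to an arbitrarily small power of the length scale. Sections 5 and 6 remove that power by following shocks through all smaller scales. Section 7 builds the approximation.

We use Kruzhkov's doubling of variables [12], velocity averaging [14], the blow-up method of De Lellis, Otto and Westdickenberg [7], and Silvestre's oscillation estimate and anisotropic scaling [17]. The use of a regularity scale follows Cheeger and Naber [5]. The rearrangement in Section 4 is related to Brenier's transport-collapse method [2].

## 2 Fractional $BV$ spaces in several variables

**Definition 2.1** ([9]). A function $u$ belongs to $BV^s_{loc}(\Omega)$ if $u=L\circ v$ a.e., where $v\in BV_{loc}(\Omega)$ and $L:\mathbb R\to\mathbb R$ is $s$-Hölder.

In one variable this corresponds to finite $1/s$-variation, by Bruneau's theorem [3].

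**Lemma 2.2.** *Let $|u|\le1$ and $p>p_0\ge1$. Suppose that for each $\sigma\in(0,1]$ there is $w_\sigma$ with $|u-w_\sigma|\le\sigma$ a.e. and $|Dw_\sigma|(K)\le C_K\sigma^{1-p_0}$ for all $K\Subset\Omega$. Then $u\in BV^{1/p}_{loc}(\Omega)$.*

*Proof.* Take an integer $b$ with $b^{p-1}\ge20$. For $t\in(0,1)$ put $n_{-1}=0$ and
$$n_j=\lfloor b^jw_{b^{-j}}+t\rfloor,\qquad v=\sum_{j\ge0}b^{-jp}(n_j-bn_{j-1}).$$
Then $|u-b^{-j}n_j|\le2b^{-j}$ and $|n_j-bn_{j-1}|\le3b$. The coarea formula gives $\int_0^1|Dn_j|(K)\,dt\le C_Kb^{jp_0}$, so $v\in BV_{loc}$ for a.e. $t$.

If $j$ is the first index with $n_j(X)\ne n_j(Y)$, then $|v(X)-v(Y)|\ge\frac12b^{-jp}$ and $|u(X)-u(Y)|\le4b^{1-j}$. If there is no such index, $u(X)=u(Y)$. So $u$ is a $1/p$-Hölder function of $v$, and this function extends to $\mathbb R$. ∎

## 3 Sharp smoothing for multi-D entropy solutions

Let $F$ be nonlinear, and let $u:\Omega\to[-1,1]$ be an entropy solution of (1.1) in an open set $\Omega\subset\mathbb R^{1+m}$.

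**Theorem 3.1.** *If $m\le2$ or $d_F\le5$, then $u\in BV^s_{loc}(\Omega)$ for every $s<1/d_F$. Without this restriction, the same holds for every $s<1/(d_F+2)$.*

By Lemma 2.2, this follows from the next estimate.

**Theorem 3.2.** *Let $m\le2$ or $d_F\le5$, and let $\varepsilon>0$. For every $\sigma\in(0,1]$ there is $w$ such that*
$$\|u-w\|_{L^\infty(\Omega)}\le\sigma,\qquad |Dw|(K)\le C\sigma^{1-d_F-\varepsilon}\quad\text{for }K\Subset\Omega,$$
*where $C$ depends only on $F,\varepsilon,K,\Omega$. Without the restriction, the bound is $C\sigma^{-1-d_F}$.*

The inequality $|u(X)-u(Y)|^p\le C|v(X)-v(Y)|$ and the standard properties of $BV$ give the following.

**Corollary 3.3.** *Let $m\le2$ or $d_F\le5$, and let $p>d_F$. Then $u(t,\cdot)\in BV^{1/p}_{loc}$ for a.e. $t$, and $u$ has locally finite $p$-variation on a.e. line in any given direction. For $K\Subset\Omega$ and small $Y$,*
$$\int_K|u(X+Y)-u(X)|^p\,dX\le C|Y|,\qquad\int_{J_u\cap K}|u^+-u^-|^p\,d\mathcal H^m<\infty.$$

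**Remark 3.4 (optimality).** The following example is of the type used in [4]. Choose $v_0$ and a unit vector $\xi$ with $\xi\cdot F^{(i)}(v_0)=0$ for $2\le i\le d_F$. Let $z$ consist of adjacent tents of slope one and heights $1/(j\log^2j)$, $j\ge3$. Put $u_0=v_0\pm z(\xi\cdot x)^{1/d_F}$, with the sign chosen so that $|u_0|\le1$. Then $\xi\cdot F'(u_0)$ is Lipschitz, so for a short time the solution is a reparametrization of $u_0$. Its $p$-variation along $\xi$ is infinite for $p<d_F$. Thus Theorem 3.1 fails for $s>1/d_F$.

### 3.1 Reductions and notation

Put $d=d_F$ and $n=d+1$. There are smooth functions $c_i$ with $F^{(d+2)}=\sum_{i=2}^{d+1}c_iF^{(i)}$ on $[-1,1]$. Extend them smoothly to $\mathbb R$. The components of $F''$ are independent solutions of a linear differential equation of order $d$. Complete them to a basis of solutions on $\mathbb R$ and integrate twice. This gives
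$$A(v)=(v,F_1(v),\dots,F_d(v)),\qquad A'(v),\dots,A^{(d+1)}(v)\text{ independent for all }v.$$
After adding $d-m$ variables on which it does not depend, $u$ is an entropy solution of $\operatorname{div}A(u)=0$ in $n$ variables.

Let $\mathbf C=(-1,1)^n$. By dilation, slicing and a partition of unity, it suffices to take $u$ defined on $\mathbf C$ and to construct $w$ on $\frac12\mathbf C$ for small $\sigma$.

Let $q(a,b)=\operatorname{sgn}(a-b)(A(a)-A(b))$. For entropy solutions $u,u'$, Kruzhkov's inequality [12] says that $\mathcal D(u,u'):=-\operatorname{div}q(u,u')\ge0$. We write
$$\nu_k=\tfrac12\mathcal D(u,k)=-\operatorname{div}\big[(A(u)-A(k))1_{u>k}\big],\qquad\nu=\int\nu_k\,dk.$$
These measures have locally bounded mass, and $\nu_k=0$ for $|k|\ge1$. If $I$ has endpoints $a<b$, the truncation $u_I=\min(b,\max(a,u))$ satisfies
$$\operatorname{div}A(u_I)=\nu_b-\nu_a.\tag{3.1}$$

### 3.2 Scaling and known estimates

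Let $M_{v,\sigma}$ be the matrix with columns $\sigma^iA^{(i+1)}(v)/i!$, $0\le i\le d$. Define the *box*
$$P(X,v,\sigma,\tau)=X+\tau M_{v,\sigma}\mathbf C.$$
We have $P(X,v,\sigma,\tau)\subset P(X,v,\kappa\sigma,\kappa^{-d}\tau)$ for $\kappa\le1$. By Taylor's formula,
$$P(X,v',\sigma',\tau)\subset P(X,v,\sigma,C'\tau)\quad\text{if }|v-v'|+\sigma'\le C\sigma.\tag{3.2}$$

For a box $P$, the function $u_P(Y)=(u(X+\tau M_{v,\sigma}Y)-v)/\sigma$ is an entropy solution with velocity $M_{v,\sigma}^{-1}A'(v+\sigma\,\cdot)$. This change multiplies the masses of $\mathcal D$ and $\nu_k$ by $2^n\tau/(\sigma|P|)$, and that of $\nu$ by $2^n\tau/(\sigma^2|P|)$.

As $\sigma\to0$ the velocity tends to the Burgers velocity $(1,v,\dots,v^d)$, which is itself invariant under rescaling. So $A$, its iterated rescalings with $|v|\le1$ and $\sigma\le\frac12$, and their limits form a compact, uniformly nondegenerate family $\mathcal F$ of smooth fluxes on $[-2,2]$.

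Let $\mathcal S$ be the set of entropy solutions on $\mathbf C$ with $|u|\le1$, each paired with its flux in $\mathcal F$. Let $\mathcal S_B$ be the subset with the Burgers flux. There is $\gamma\in(0,1)$ such that, uniformly on $\mathcal S$, for $K\Subset\mathbf C$ and small $Y$,
$$\int_K|u(X+Y)-u(X)|\,dX\le C_K|Y|^\gamma,\tag{3.3}$$
$$\|(u-k)_\pm\|_{L^\infty(K)}\le C_K\|(u-k)_\pm\|_{L^1(\mathbf C)}^\gamma.\tag{3.4}$$
The first is velocity averaging [14], and the second is Silvestre's De Giorgi estimate [17]. In particular, $\mathcal S$ is compact in $L^1$.

**Lemma 3.5.** *For each $\sigma>0$ there is $C_\sigma$ with the following property. If $u$ is an entropy solution on $B(X,C_\sigma\rho)$ with flux in $\mathcal F$, $|u|\le1$ and $\operatorname{osc}_{B(X,\rho)}u\ge\sigma$, then $\nu(B(X,C_\sigma\rho))\ge\rho^d/C_\sigma$.*

*Proof.* Otherwise, after dilating to $\rho=1$, a sequence of counterexamples converges to an entire solution with $\nu=0$. For a.e. $k$, the set $\{u>k\}$ is then invariant along $A'(k)$. For nearby levels $k_0<\dots<k_d$ the vectors $A'(k_i)$ span $\mathbb R^n$. Hence every translate of $\{u>k_d\}$ lies in $\{u>k_0\}$, and the limit is constant. This contradicts (3.4). ∎

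## 4 The scale of oscillations

Fix a small $c_0>0$. For $u\in\mathcal S$, a Lebesgue point $X$, $\sigma\le\frac12$ and $0<\theta<1$, set
$$T_u(X,\sigma)=\sup\{\tau\le c_0\operatorname{dist}(X,\partial\mathbf C):|u-u(X)|\le\sigma\text{ a.e. in }P(X,u(X),\sigma,\tau)\},$$
$$\mathcal N_u(\sigma)=\int_{\mathbf C}T_u(X,\sigma)^{-\theta}\,dX.$$

**Proposition 4.1.** *For all $\theta<1$ and $\lambda>0$, uniformly on $\mathcal S$,*
$$\mathcal N_u(\sigma)\le C\sigma^{-\lambda}.\tag{4.1}$$

If $|u(X+Y)-u(X)|>\sigma$, then $T_u(X,\sigma)\le C|Y|\sigma^{-d}$. So (4.1) gives, in passing, $u\in W^{s,d}_{loc}$ for $s<1/d$, for any $d$.

Some estimates below are proved only for points, or centers of boxes, in $\frac12\mathbf C$. They extend to $\mathbf C$ by a Whitney decomposition: a Whitney cube of side $\ell$ contributes a factor $\ell^{n-\theta}$, and $\sum\ell^{n-\theta}<\infty$.

For instance, Lemma 3.5 and Fubini's theorem give $|\{T_u(\cdot,\sigma)\le\tau\}\cap\frac12\mathbf C|\le C_\sigma\tau$. Thus $\sup_{\mathcal S}\mathcal N_u(\sigma)<\infty$ for every $\theta<1$, locally uniformly in $\sigma$. Since $\theta$ can be increased, the functions $T_u(\cdot,\sigma)^{-\theta}$ are uniformly integrable.

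For dyadic $\tau$, take a maximal family of points $X_i\in\{\tau<T_u(\cdot,\sigma)\le2\tau\}$ whose boxes $P(X_i,u(X_i),\sigma,c\tau)$ are disjoint, with $c$ small. Let $\mathcal P(\sigma,\tau)$ be the family of boxes $P(X_i,u(X_i),\sigma,\tau)$.

When two such boxes meet, their central values differ by at most $2\sigma$. By (3.2), the boxes have bounded overlap, and the concentric half boxes cover $\{\tau<T_u\le2\tau\}$. On each box, $T_u(\cdot,\sigma/2)\le C\tau$. Hence
$$\sum_\tau\tau^{-\theta}\sum_{P\in\mathcal P(\sigma,\tau)}|P|\le C\mathcal N_u(\sigma/2),\tag{4.2}$$
and, by rescaling,
$$\mathcal N_u(\sigma\sigma')\le C\sum_\tau\tau^{-\theta}\sum_{P\in\mathcal P(\sigma,\tau)}|P|\,\mathcal N_{u_P}(\sigma').\tag{4.3}$$
Taking $\sigma'=\frac14$ shows that (4.1) holds with some finite $\lambda$.

**Lemma 4.2.** *Let $\mathcal K=\mathcal S$ or $\mathcal S_B$, and let $\Phi:\mathcal K\to[0,\infty]$ be lower semicontinuous. Assume (4.1) holds uniformly on $\{\Phi=0\}$ for all $\theta,\lambda$. Put*
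$$V_\eta(\sigma,\tau)=\sum\{|P|:P\in\mathcal P(\sigma,\tau),\ \Phi(u_P)>\eta\}.$$
*Given $\theta,\lambda$, there are $\eta,C>0$ such that for every $u\in\mathcal K$,*
$$\sum_\tau\tau^{-\theta}V_\eta(\sigma,\tau)\le H\sigma^{-\lambda}\text{ for all }\sigma\quad\Longrightarrow\quad\mathcal N_u(\sigma)\le C(1+H)\sigma^{-\lambda}.$$

*Proof.* If $u_j\to u$ in $\mathcal S$ and a.e., then (3.4) gives $\liminf T_{u_j}(X,\sigma)\ge2^{-d-1}T_u(X,\sigma/2)$ a.e. By uniform integrability, $\limsup\mathcal N_{u_j}(\sigma)\le2^{d+1}\mathcal N_u(\sigma/2)$.

By compactness, for each large $R$ there is therefore $\eta$ such that $\Phi(u)\le\eta$ implies $\mathcal N_u(1/R)\le CR^{\lambda/2}$, with $C$ independent of $R$. Now (4.2) and (4.3) give
$$\mathcal N_u(\sigma/R)\le CR^{\lambda/2}\mathcal N_u(\sigma/2)+C_RH\sigma^{-\lambda}.$$
Choose $R$ with $CR^{\lambda/2}\le\frac12(R/2)^\lambda$ and iterate. ∎

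*Proof of Proposition 4.1.* Steps 1–4 treat $\mathcal S_B$ by induction on $d$. For $d=0$ the solutions are constant. Let $\mathbf e$ be the last coordinate vector, so that $M_{v,\sigma}\mathbf e=\sigma^d\mathbf e$. Write $u_z=u(\cdot+z\mathbf e)$ and $\zeta=\operatorname{dist}(\cdot,\mathbb R^n\setminus\mathbf C)$.

**Step 1:** *(4.1) holds if $\nu_k=0$ for every $k$ in the essential range $Z$ of $u$.*

The function $\mu(k)=\int\zeta\,d\nu_k$ has derivative $-A'(k)\cdot\int1_{u>k}\nabla\zeta$. So $\mu''$ is a measure of bounded mass.

For each interval of the grid $\frac\sigma2\mathbb Z$ lying in the convex hull of $Z$, take the smallest interval $I$ that contains it and has endpoints in $Z$. The distinct intervals $I$ have bounded overlap. Since $\mu$ vanishes at their endpoints,
$$\sum_I|I|^{-2}\int_I\mu\le C|\mu''|(\mathbb R)\le C.$$

By (3.1), each $u_I$ is an entropy solution, with measures $\nu_k$ for $k\in I$. Let $X\in\frac12\mathbf C$ satisfy $T_u(X,\sigma)<\tau$, with $\tau$ small. Then for some $I$ within distance $\sigma/2$ of $u(X)$, the function $u_I$ has oscillation $|I|$ on $P(X,\inf I,|I|,C\tau)$.

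By Lemma 3.5 for the rescaled $u_I$ and Fubini's theorem, these points have measure at most $C\tau|I|^{-2}\int_I\mu$. Summing over $I$ gives $C\tau$, so $\mathcal N_u(\sigma)\le C$.

**Step 2:** *If $B=|\partial_{\mathbf e}u|(\mathbf C)<\infty$, then $\mathcal N_u(\sigma)\le C(1+B)\sigma^{-\lambda}$.*

Use Lemma 4.2 with $\Phi(u)=|\partial_{\mathbf e}u|(\mathbf C)$. Its zeros are solutions of the Burgers equation in dimension $d-1$. Boxes project onto the boxes of that equation, so the induction hypothesis applies. By scaling and bounded overlap, $V_\eta\le C\tau\sigma^{d-1}B/\eta$.

**Step 3:** *(4.1) holds if $\mathcal D(u,u_z)=0$ for $0\le z\le1$.*

Call two entropy solutions *compatible* if their $\mathcal D$ vanishes. If $u,u'$ are compatible, then $u\vee u'$ and $u\wedge u'$ are weak solutions, because $2A(u\vee u')=A(u)+A(u')+q(u,u')$. The maximum of two entropy subsolutions is an entropy subsolution [17, Section 2], and symmetrically for the minimum. So both are entropy solutions. The identity
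$$q(u\vee u',w)+q(u\wedge u',w)=q(u,w)+q(u',w)$$
shows that they are compatible with every $w$ that is compatible with $u$ and $u'$.

We can therefore sort any finite list of the translates $u_z$, $0<z<\frac18$, on $\frac78\mathbf C$. The resulting order statistics are entropy solutions compatible with all these translates.

Let $U_\alpha(X)$, $0<\alpha<1$, be the quantile function of $z\mapsto u_z(X)$, with $z$ uniform in $(0,\frac18)$. The order statistics of equally spaced translates converge to it in $L^1(dX\,d\alpha)$. So for a.e. $\alpha$, $U_\alpha$ is an entropy solution compatible with each of these $u_z$.

Moving $X$ by $h\mathbf e$ changes the distribution of values by $O(h)$ in total variation. Hence $\int_0^1|\partial_{\mathbf e}U_\alpha|(\frac78\mathbf C)\,d\alpha\le C$, and Step 2 applies to $U_\alpha$ with an integrable constant.

Fix $\eta'>0$ and a small $\tau$. Call a pair $(X,k)$ *good* if, with $P'=P(X,k,\sigma,C\tau)$,
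$$\mathcal D(u_z,k)(P')\le\eta'\sigma|P'|/\tau\quad\text{for all }0<z<\tfrac18.$$
We have $\mathcal D(u_z,k)=\operatorname{div}[q(u_z,U_\alpha)-q(u_z,k)]$. Testing with a cutoff adapted to $P'$ shows that $(X,U_\alpha(X))$ is good whenever $T_{U_\alpha}(X,c\eta'\sigma)\ge C_{\eta'}\tau$.

For fixed $X$, the variables $U_\alpha(X)$ and $u_z(X)$ have the same law. Let $\theta<\theta'<1$. By Step 2, the pairs $(X,z)$ with $X\in\frac34\mathbf C$ for which $(X,u_z(X))$ is not good have measure at most $C_{\eta'}\tau^{\theta'}\sigma^{-\lambda}$. Put $Y=X+z\mathbf e$. Outside a set of $Y\in\frac58\mathbf C$ of measure $C_{\eta'}\tau^{\theta'}\sigma^{-\lambda}$, we get
$$\nu_{u(Y)}(P')\le\eta'\sigma|P'|/\tau,\qquad P'=P(Y,u(Y),\sigma,C\tau).\tag{4.4}$$

Now use the continuous functional $\Phi(u)=\int_{\mathbf C}\big(\int\zeta\,d\nu_{u(Y)}\big)dY$, whose zeros are covered by Step 1. The inner integral is bounded. If $\eta'=c\eta$, then (4.4) must fail on a fraction $c\eta$ of every box with $\Phi(u_P)>\eta$. So $V_\eta\le C_\eta\tau^{\theta'}\sigma^{-\lambda}$, and Lemma 4.2 applies.

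**Step 4:** *(4.1) holds on $\mathcal S_B$.*

Suppose it holds with some $\lambda>1-\theta$. For small $z>0$,
$$\int_{\frac34\mathbf C}|u_z-u|\le C\int_0^{1/2}\min(1,z^\theta s^{-d\theta-\lambda})\,ds\le Cz^{\theta/(d\theta+\lambda)}.$$
The same bound holds for $\mathcal D(u,u_z)(\frac58\mathbf C)$.

Use the continuous functional $\Phi(u)=\int_0^1\int\zeta\zeta_z\,d\mathcal D(u,u_z)\,dz$, whose zeros are covered by Step 3. A unit translation of $u_P$ is a translation of $u$ by $\tau\sigma^d\le\sigma^d$. Therefore
$$V_\eta\le C\frac{\tau}{\eta\sigma}\,\sigma^{d\theta/(d\theta+\lambda)}\le C_\eta\tau\sigma^{-\lambda}.$$
Also $V_\eta\le C$, so $\sum_\tau\tau^{-\theta}V_\eta\le C_\eta\sigma^{-\theta\lambda}$.

Lemma 4.2 now improves $\lambda$ to $\theta\lambda$. After finitely many repetitions, $\lambda\le1-\theta$. Since $\mathcal N_u$ increases with $\theta$, letting $\theta\to1$ gives every $\lambda>0$.

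**Step 5:** *General flux.* Let $\Phi$ be the distance from the velocity to the Burgers velocity. Then $V_\eta=0$ for small $\sigma$, and (4.2) controls the other values of $\sigma$. Lemma 4.2 concludes the proof. ∎

## 5 A potential for the splitting of shocks

From now on $u$ is the solution of Section 3.1, $\varepsilon>0$ is small, and $\sigma$ is small. Put
$$\sigma_1=\tfrac16(12n)^{-2d-3}\sigma,\qquad\eta=\sigma^{2/\gamma},\qquad\Lambda=\sigma^{-2}\eta^{-1}.$$
Exponents written $\sigma^{-C}$ never depend on $\varepsilon$.

Let $I=(a,b)\subset[-1,1]$ have length $\ell$, and let $g=c+\xi\cdot A$. Rescaling and the equivalence of norms in finite dimension give
$$\ell^{d+1}|\xi|+\ell^i\sup_I|g^{(i)}|\le C_i\,\ell^{-1}\int_I|g|.\tag{5.1}$$

A *profile* on $I$ is a function $g\in\operatorname{span}(1,v,F_1,\dots,F_m)$ that is nonnegative on $I$. Throughout, its coefficients are bounded by a fixed constant. The model is the dissipation at level $k$ of a planar shock with end states $a$ and $b$. Define
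$$N=\ell^{-2}\int_Ig,\qquad E_a=g'(a)+\Lambda\sqrt{g(a)\textstyle\int_Ig},\qquad E_b=-g'(b)+\Lambda\sqrt{g(b)\textstyle\int_Ig}.$$

Let $\ell\ge\sigma_1$, and put $G(s)=g(a+\ell s)/\ell$. Then $N=\int_0^1G$, and each derivative of $G$ is $O(N)$. Expand $G\ge0$ at $0$ to first and second order and optimize in $s$. This gives $-G'(0)\le C\sqrt{NG(0)}$, and then
$$E_a\ge|G'(0)|+\tfrac\Lambda2\sqrt{g(a)\textstyle\int_Ig}\ge|G'(0)|+\sqrt{NG(0)},\qquad G''(0)\ge-C\sqrt{NE_a}.\tag{5.2}$$
The same holds at $b$. For $\ell\ge\sigma_1$ set
$$\Psi(I,g)=\ell^\varepsilon\Big[N+K_1\ell\big(g''(a)+g''(b)\big)+K_2\big(\sqrt{NE_a}+\sqrt{NE_b}\big)+K_3(E_a+E_b)\Big]+K_4\ell\int_Ig.$$
For $\ell<\sigma_1$ set $\Psi=0$.

The function $\Psi$ is concave and homogeneous of degree one in $g$. On $\{\ell\ge\sigma_1\}$ it is $\frac14$-Hölder in $(a,b,g)$, with constant $C\sigma^{-C}$. If $K_2\ge CK_1$ and $K_3\ge1$, then (5.2) gives, for $\ell\ge\sigma_1$,
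$$\ell^\varepsilon(N+E_a+E_b)\le\Psi(I,g)\le C(N+E_a+E_b).\tag{5.3}$$

The next lemma is the only source of the restriction in Theorem 3.1.

**Lemma 5.1.** *Let $m\le2$ or $d\le5$. One can choose $K_1,\dots,K_4$, depending only on $A$ and $\varepsilon$, so that if $k\in I$ and $g(k)\le\delta\le1$, then*
$$\Psi((a,k),g)+\Psi((k,b),g)\le\Psi(I,g)+C\sigma^{-C}\delta^{1/8}.$$

*Proof.* Write $o$ for any term of size $C\sigma^{-C}\delta^{1/8}$. Put $k=a+x\ell$ and $y=1-x$. By symmetry, assume $y\le\frac12$. We may also assume $x\ell\ge\sigma_1>\sqrt\delta$.

If $y\ell\le\sqrt\delta$, the claim follows from Hölder continuity. Otherwise $g\ge0$ forces $|g'(k)|\le C\sqrt\delta$. So the terms $E_k$ of both pieces, and their square roots, are $o$. Write
$$G(s)=G(x)+G'(x)(s-x)+(s-x)^2h(s),\qquad\|h\|_{C^3}\le CN.$$
Let $\iota=1$ if $y\ell\ge\sigma_1$, and $\iota=0$ otherwise.

**Step 1:** *The boundary values of $h$.* Let $S=|h(0)|+|h'(0)|+|h(1)|+|h'(1)|$. By (5.2), $|h(0)|+|h'(0)|\le CE_a+o$. At the other end,
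$$y|h(1)|\le C\sqrt{Ny^2|h(1)|}\le CE_b+o,\qquad y^2h'(1)=G'(1)-2yh(1)+o.$$
Thus $y^2(|h(1)|+|h'(1)|)\le CE_b+o$; the errors so far have order $\delta^{1/4}$. Interpolating with the bound $CN$ gives
$$yS\le CyE_a+C\sqrt{NE_b}+o.\tag{5.4}$$

**Step 2:** *The second derivatives.* The $K_1$ term decreases by $\ell^\varepsilon K_1\Delta(h)$, where
$$\Delta(h)=G''(0)+G''(1)-x^{1+\varepsilon}\big(G''(0)+G''(x)\big)-\iota y^{1+\varepsilon}\big(G''(x)+G''(1)\big).$$
This is linear in $h$, and $|\Delta(h)|\le Cy\|h\|_{C^3}$. We claim that
$$\Delta(h)\ge y\,(cN-CS-C\ell N)-o.\tag{5.5}$$

*Case $d\le5$.* By (5.1), $|G^{(7)}|\le C\ell N$. So $h$ is within $C\ell N$ of a quartic in $C^3$. With $h_0=s^2(1-s)^2$, there is therefore $\kappa$ such that
$$\|h-\kappa h_0\|_{C^3}\le C(S+\ell N).$$
Integrating $G$ gives $\kappa\ge cN-C(S+\ell N)-o$. The second derivatives of $(s-x)^2h_0$ at $0,x,1$ are $2x^2$, $2x^2y^2$, $2y^2$. Hence
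$$\Delta(h_0)\ge2(x^2+y^2-x^3-y^3-x^2y^2)=2xy(1-xy)\ge\tfrac34y,$$
and (5.5) follows.

*Case $m\le2$.* Since $|\Delta(h)|\le CyN$, it is enough to show $\|h\|_\infty\le CS$ for small $\ell$. Suppose this fails along intervals shrinking to a point $v_0$. After subtracting the affine part and normalizing, we obtain a limit $G\ne0$ divisible by $s^2(s-x)^2(1-s)^2$, with $\frac12\le x\le1$.

Near $v_0$, every $g''$ has the form $(v-v_0)^jp(v)(\alpha+\alpha'z(v)^l)$. Here $j,l,p,z$ are fixed, $p(v_0)\ne0$, and $z$ is a local coordinate vanishing at $v_0$. So the limit $G''$ is affine if $\operatorname{dist}(I,v_0)/\ell\to\infty$. Otherwise it has the form $(s-s_0)^j(\alpha+\alpha'(s-s_0)^l)$. In both cases $G''$ has at most three real zeros, and only $s_0$ can be multiple.

If $x<1$, Rolle's theorem gives four zeros of $G''$, which is impossible. If $x=1$, then $G''$ has a double zero at $1$. So $s_0=1$, and $G$ is a sum of at most two powers of $s-1$. Such a function has no double zero at $0$. This proves (5.5).

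**Step 3:** *Choice of the constants.* The values of $N$ on the two pieces are at most $N/x^2$ and, if $\iota=1$, at most $CyN+o$. The numbers $E_a,E_b$ do not increase under splitting. By (5.4) and (5.5), the total decrease of $\Psi$, divided by $\ell^\varepsilon$, is at least
$$\begin{aligned}
&-CyN+K_1\big(cyN-C\ell yN-CyE_a-C\sqrt{NE_b}\big)\\
&+K_2\big(\sqrt{NE_b}-2y\sqrt{NE_a}-C\sqrt{yNE_b}\big)\\
&+c_\varepsilon K_3(yE_a+E_b)+K_4\ell^{3-\varepsilon}yN-o.
\end{aligned}$$
Choose $K_1$ with $cK_1\ge C+2$, and then $K_2\ge CK_1$. By Young's inequality, the two negative $K_2$ terms are bounded by $yN+CK_2^2(yE_a+E_b)$. Choose $K_3$ to absorb the multiples of $yE_a$ and $E_b$. Finally choose $K_4$ so that $CK_1\ell\le1+K_4\ell^{3-\varepsilon}$ for all $\ell\le2$. ∎

## 6 Following shocks through all scales

### 6.1 Chains of cubes

A *cube* of dyadic size $r$ is a set $Q=X_Q+r\mathbf C$ with $X_Q\in r\mathbb Z^n$. Let $\phi_Q$ be its tensor hat function. Then
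$$\phi_Q=\sum_{Q'}\phi_Q(X_{Q'})\,\phi_{Q'},$$
where $Q'$ runs over the cubes of size $r/2$ with $X_{Q'}\in Q$. These are the *children* of $Q$, and they lie in $Q$.

A *chain* starts at a cube of size $1/32$ meeting $\frac12\mathbf C$ and passes from parent to child. Only cubes in chains are considered. The *weight* $\omega$ of a chain is the product of the coefficients $\phi_Q(X_{Q'})$ along it. The chains ending at a given cube have total weight at most one.

Put $\mu_Q(k)=r^{-d}\int\phi_Q\,d\nu_k$. Then
$$\mu_Q=2^{-d}\sum_{Q'}\phi_Q(X_{Q'})\mu_{Q'}.\tag{6.1}$$

Call $Q$ *busy* if $\operatorname{osc}_Qu\ge\sigma$. If $\operatorname{osc}_Qu>2s$, then $T_u(\cdot,s)\le Crs^{-d}$ on $Q$. Summing (4.1) over dyadic $s$ gives
$$\sum_{Q\text{ busy of size }r}r^d\operatorname{osc}_Qu\le C\sigma^{1-d}(\sigma r)^{-\varepsilon}.\tag{6.2}$$

We use the parameters
$$\Gamma=\sigma^{-d^2-1},\qquad\beta=\sigma^{C_1},\qquad r_0\simeq\sigma^{C_2}\text{ dyadic},\qquad\delta_r=r^{\gamma/4}.$$
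The exponent $C_1$ is fixed in Lemma 7.1. Then $C_2$ is taken large; in particular $\delta_{r_0}\le\beta$.

A quantity at size $r\le r_0$ is *negligible* if it is bounded by $C\sigma^{-C}r^c$, with exponents $C,c>0$ independent of $C_2$ and $\varepsilon$. By (6.2), for large $C_2$, the sum of $r^d$ times a negligible quantity over all busy cubes of all sizes $r\le r_0$ is bounded.

For $r\le r_0$ put
$$Q^*=X_Q+\Gamma r\mathbf C,\qquad Z_Q=\{k:\nu_k(Q^*)\le\delta_rr^d\}.$$
The sets $Z_Q$ are closed, and the cubes $Q^*$ are nested along chains. We declare two kinds of cubes *exceptional*.

*First kind.* These are the cubes for which
$$|\{Y\in Q^*:u(Y)\notin Z_Q\}|\le\delta_rr^n\tag{6.3}$$
fails. For a symmetric test function $\psi$,
$$4\iint\psi(X,Y)\,d\nu_{u(Y)}(X)\,dY=\iint q(u(X),u(Y))\cdot(\nabla_X+\nabla_Y)\psi\,dX\,dY.$$
Take for $\psi$ a fixed cutoff in $X+Y$ times a cutoff at $|X-Y|\le C\Gamma r$. By (3.3), the right side is at most $C(\Gamma r)^{n+\gamma}$. Each cube of the first kind has $\int_{Q^*}\nu_{u(Y)}(Q^*)\,dY\ge\delta_r^2r^{n+d}$, and the $Q^*$ overlap at most $C\Gamma^n$ times. So at size $r$ these cubes satisfy $\sum r^d\le C\sigma^{-C}r^{\gamma/2}$.

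*Second kind.* For each busy cube $R$ of size $r_R\le r_0$, choose a $\sigma_1$-net of $Z_R\cap[-1,1]$ with at most $C/\sigma$ points. For each $k$ in the net, consider the descendants $Q$ of $R$ with $\nu_k(Q^*)>\beta r^d$. Select among them, greedily by decreasing size, a maximal family $Q_i$ with disjoint $Q_i^*$. Then $\sum r_i^d\le\delta_{r_R}r_R^d/\beta$. Declare exceptional every cube $Q$ of size $r_i$ for which $Q^*$ meets $Q_i^*$.

By (6.2), the two kinds together satisfy
$$\sum_{Q\text{ exceptional}}r^d\le C\sigma^{-C}r_0^{\gamma/8}.\tag{6.4}$$

Call a cube *regular* if it is busy, has size at most $r_0$, and is not exceptional. For a chain ending at a regular cube $Q$, let $Z$ be the union of the sets $Z_R$ over its last uninterrupted run of regular cubes. Then
$$\text{every point of }Z\cap[-1,1]\text{ is within }\sigma_1\text{ of some }k\text{ with }\nu_k(Q^*)\le\beta r^d.\tag{6.5}$$
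Indeed, otherwise $Q^*$ would meet some $Q_i^*$ with $r\le r_i\le r_R$, and the cube of size $r_i$ in the run would be exceptional.

The *gaps* of the chain are the components of $\mathbb R\setminus Z$ of length at least $\sigma_1$. Let $I=(a,b)$ be a gap. By (6.3), $|\{u\in I\}\cap Q^*|\le\delta_rr^n$. So if $Q'$ is $Q$ or a child of $Q$, of size $r'$, then on $\bar I$ the function $\mu_{Q'}$ is within $C\delta_r$ of
$$g_{Q',I}(k)=r'^{-d}\int\nabla\phi_{Q'}\cdot(A(u)-A(k))1_{u\ge b}+C\delta_r.$$
The added constant makes this function nonnegative on $I$. It is a profile, because $u$ does not depend on the $d-m$ added variables.

### 6.2 The potential at the initial scale

**Lemma 6.1.** *Summing over the regular cubes of size $r_0$ and their gaps,*
$$\sum r_0^d\,\Psi(I,g_{Q,I})\le C(\sigma r_0)^{-\varepsilon}.$$

*Proof.* Write $r=r_0$. Let $\Delta_h^l$ denote the $l$-th difference in $k$ with step $h$, and put
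$$\Omega_l(h)=\sum_{Q\text{ of size }r}r^d\|\Delta^l_h\mu_Q\|_{L^1(\mathbb R)}.$$
Fix $l\ge d+2+2/\varepsilon$. We first show that
$$\Omega_l(h)\le Ch^{2}(hr)^{-\varepsilon}.\tag{6.6}$$
For $h\ge r^{\varepsilon/2}$ this follows from $\Omega_l\le C$.

Otherwise put $H=lh$ and fix $k\in[-1-H,1]$. We have $\Delta_h^l\nu_k=-\operatorname{div}\Theta(u)$, where

- $\Theta=0$ for $u\le k$;
- $|M_{k,H}^{-1}\Theta|\le Ch$ for $k<u<k+H$;
- $|\Theta|\le Ch^l$ for $u\ge k+H$.

Multiply each $\phi_Q$ by a partition of unity adapted to a lattice of boxes $P(\cdot,k,H,r)$. Call such a box *calm* if $|u-k|\le3H$ on its double.

On a box that is not calm, every point with $k<u<k+H$ has $T_u(\cdot,H)\le Cr$. Integrating by parts and then integrating in $k$, these boxes contribute at most
$$Ch^2r^{-1}|\{T_u(\cdot,H)\le Cr\}|+Ch^{l-d}r^{-1}\le Ch^2r^{\theta-1}\mathcal N_u(H)+Ch^2.$$

On a calm box, $T_u(\cdot,6H)\ge cr$ a.e. So the calm boxes lie in the finite union of the closed half boxes of $\mathcal P(6H,\tau)$, $\tau\ge cr/2$. Each of these has $\nu$-mass at most $Ch^2|P|/\tau$. By (4.2), the calm boxes contribute at most $Ch^2r^{\theta-1}\mathcal N_u(3H)$. Proposition 4.1 gives (6.6).

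Marchaud's inequality [8, Chapter 2], whose proof applies to vector-valued functions, states that
$$\Omega_2(h)\le Ch^2\int_h^\infty s^{-3}\sup_{h'\le s}\Omega_l(h')\,ds.$$
Hence $\Omega_2(h)\le Ch^2(hr)^{-\varepsilon}$.

The endpoints of a gap lie in $Z_Q$, so $g(a)$ and $g(b)$ are negligible. By (5.3), $\Psi\le CN$ up to a negligible term. For $\ell$ below a fixed $\ell_0$ and $h\in[\ell/8,\ell/4]$,
$$\int_I|g|\le C\int_a^{b-2h}|\Delta_h^2g|+C\ell\big(|g(a)|+|g(b)|\big).$$
Indeed, the right side is a norm on polynomials of degree at most $d+1$, and the rescaled space tends to that space as $\ell\to0$. Gaps longer than $\ell_0$ contribute $O(1)$ in total. The others contribute at most $C+C\sum h^{-2}\Omega_2(h)$, summed over dyadic $h\in[\sigma_1/8,1]$. ∎

### 6.3 The potential at all smaller scales

A *node* is a chain ending at a child $Q'$ of a regular cube $Q$, together with a gap $I$ of the chain up to $Q$. Its *value* is $\omega r'^d\Psi(I,g_{Q',I})$. If $Q'$ is regular, the *successors* of the node are obtained by appending a child of $Q'$ and choosing a gap $I'\subset I$ of the chain up to $Q'$. The nodes form a forest.

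**Proposition 6.2.** *Let $m\le2$ or $d\le5$. Any family of nodes, none descending from another, has total value at most $C\sigma^{-C\varepsilon}$.*

*Proof.* Consider a node with $Q'$ regular. Any endpoint of a new gap that lies inside $I$ belongs to $Z_{Q'}$, so $g_{Q',I}$ is negligible there. Applying Lemma 5.1 at most $C/\sigma$ times gives
$$\sum_{I'}\Psi(I',g_{Q',I})\le\Psi(I,g_{Q',I})+\text{negligible}.$$
By (6.1), Hölder continuity, concavity and homogeneity,
$$2^{-d}\sum_{Q''}\phi_{Q'}(X_{Q''})\Psi(I',g_{Q'',I'})\le\Psi(I',g_{Q',I})+\text{negligible}.\tag{6.7}$$
So the total value of the successors exceeds that of the node by at most $\omega r'^d$ times a negligible term. These errors have a bounded sum over the whole forest.

It remains to bound the roots. A run of regular cubes starts either at size $r_0$ or at a child of an exceptional cube. In the first case use (6.7) and Lemma 6.1. In the second use (6.4) and $\Psi\le C\sigma^{-C}$. ∎

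## 7 Construction of the $BV$ approximation

A *window* is an interval $W=[i\sigma,(i+1)\sigma]$ meeting $[-1,1]$. Let $W'$ be its open middle third, and put
$$O_+=\{u\ge\max W\},\qquad O_-=\{u\le\min W\}.$$
A cube is *mixed* for $W$ if it meets both sets in positive measure. Mixed cubes are busy.

Let $\varrho_\rho$ be a smooth even mollifier at scale $\rho$, supported in $\rho\mathbf C$ and bounded below by $c\rho^{-n}$ on $\frac\rho2\mathbf C$.

**Lemma 7.1.** *If a chain ends at a regular mixed cube $Q$, then $Z\cap W'$ does not contain $2d+2$ points at mutual distances at least $3\sigma_1$.*

*Proof.* Dilate so that $r=1$, and put $Z^\beta=\{k:\nu_k(Q^*)\le\beta\}\supset Z_Q$. If the lemma fails, (6.5) gives points $k_0<\dots<k_{2d+1}$ of $Z^\beta$ in the middle half of $W$, at mutual distances at least $\sigma_1$.

In each $[k_{2i},k_{2i+1}]$ choose an open interval $I_i$ of length at least $\sqrt\beta$, with endpoints in $Z^\beta$, which either has length at most $2\sqrt\beta$ or is disjoint from $Z^\beta$. Put $\psi_i=(u_{I_i}-\inf I_i)/|I_i|$, so that $\psi_0\ge\dots\ge\psi_d$. Let $\mathbf a_i$ be the mean of $A'$ on $I_i$.

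The field $|I_i|^{-1}(A(u_{I_i})-A(\inf I_i))-\mathbf a_i\psi_i$ is bounded by $C|I_i|1_{u\in I_i}$. So (3.1) and (6.3) give, at distance more than one from $\partial Q^*$,
$$|\mathbf a_i\cdot\nabla(\psi_i*\varrho_\rho)|\le C\rho^{-n-1}\sqrt\beta.\tag{7.1}$$

By (3.4), the set $\{u>\max W-\sigma/8\}$ has measure at least $c\sigma^{1/\gamma}$ in the double of $Q$. Let $\rho$ be a large fixed power of $\sigma$. By (3.3), this set contains a point $X_+$ with $\int\varrho_\rho(Y)|u(X_+-Y)-u(X_+)|\,dY\le\sigma/100$. Hence $\psi_d*\varrho_\rho(X_+)\ge0.9$. Symmetrically, there is $X_-$ with $\psi_0*\varrho_\rho(X_-)\le0.1$.

The Vandermonde formula gives $|\det(\mathbf a_0,\dots,\mathbf a_d)|\ge c\sigma^{d(d+1)/2}$. So we can join $X_+$ to $X_-$ by segments parallel to $\mathbf a_d,\dots,\mathbf a_0$, in this order, of total length $o(\Gamma)$. Using (7.1) on each segment and $\psi_{i-1}\ge\psi_i$ at each corner,
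$$0.1\ge0.9-C\Gamma\rho^{-n-1}\sqrt\beta.$$
This is false if $C_1$ is large. ∎

**Lemma 7.2.** *Consider a node with last cube $Q'$ and gap $I=(a,b)$ of length $\ell$. Let $k\in I\cap W'$. There are Lipschitz functions $h_\pm:Q'\to[0,1]$ with $h_+=1$ a.e. on $O_+$ and $h_-=0$ a.e. on $O_-$, such that $r'^{-n}\|h_\pm-1_{u>k}\|_{L^1(Q')}$ is negligible and, with $g=g_{Q',I}$,*
$$r'^{-d}\int\phi_{Q'}|\nabla h_\pm|\le C\ell^{-d}\Big(N+\frac{g(a)}{\eta\ell}\Big)+\text{negligible}.\tag{7.2}$$
*The first term on the right is at most $C\ell^{-d-\varepsilon}\Psi(I,g)$.*

*Proof.* Put $\rho=\delta_{r'}^{1/2}$, then dilate so that $r'=1$. Let $\chi=1_{u>k}$, $f=\chi*\varrho_\rho$, and
$$h_+=\min(1,f/\eta),\qquad h_-=\max\big(0,1-(1-f)/\eta\big).$$
By (3.4) at scale $\rho$, we have $f\ge\eta$ a.e. on $O_+$ and $1-f\ge\eta$ a.e. on $O_-$.

The function $\chi$ equals $(u_I-a)/\ell$ outside $\{u\in I\}$, a set of measure $O(\rho^2)$. By (3.3), $\|f-\chi\|_{L^1(Q')}$ is negligible. So is $\|h_\pm-\chi\|_{L^1(Q')}$, since $|h_\pm-\chi|\le|f-\chi|/\eta$.

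For $k'\in\bar I$, the definition of $\nu_{k'}$ gives
$$0\le\nu_{k'}*\varrho_\rho=-\operatorname{div}\big[(A(u)\chi)*\varrho_\rho\big]+A(k')\cdot\nabla f+O(\mathcal E),\qquad\mathcal E=1_{u\in I}*|\nabla\varrho_\rho|.$$
Here $\int_{Q'}\mathcal E\le C\rho$. Let $\mathbf b$ be the mean of $A-A(a)$ on $I$. Applying (5.1) in the variable $k'$ yields, pointwise,
$$c\,\ell^{d+1}|\nabla f|\le\mathbf b\cdot\nabla f+\nu_a*\varrho_\rho+C\mathcal E.$$
Each $h_\pm$ is a nondecreasing $\eta^{-1}$-Lipschitz function of $f$. Therefore
$$c\,\ell^{d+1}|\nabla h_\pm|\le\mathbf b\cdot\nabla h_\pm+\eta^{-1}(\nu_a*\varrho_\rho+C\mathcal E).$$

Integrate against $\phi_{Q'}$. Up to negligible errors, the first term gives $-\int\chi\,\mathbf b\cdot\nabla\phi_{Q'}=\ell N-g(a)$, and the second gives $g(a)/\eta$. This proves (7.2).

Finally, (5.1) and (5.2) give $E_a\ge c\Lambda\sqrt\ell\,g(a)\ge g(a)/(\eta\ell)$. The last assertion follows from (5.3). ∎

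*Proof of Theorem 3.2.* Assume first that $m\le2$ or $d\le5$. We construct functions $w_W:\frac12\mathbf C\to[0,1]$, equal to $1$ on $O_+$ and to $0$ on $O_-$, such that
$$\sum_W|Dw_W|(\tfrac12\mathbf C)\le C\sigma^{-d-C\varepsilon}.\tag{7.3}$$
Up to an additive constant, $w=\sigma\sum_Ww_W$ is then within $\sigma$ of $u$. Since $\varepsilon$ is arbitrary, this proves the theorem.

Fix $W$ and a very small dyadic $r_{\min}$. Stop each chain at its first cube that is not mixed or has size $r_{\min}$. Call the stopped chains *leaves*. Then $\sum_{\text{leaves}}\omega\phi_Q=1$ on $\frac12\mathbf C$.

**Step 1:** *Choice of a level.* Along each run of regular mixed cubes we keep an open interval $J$, starting from $J=W'$. Whenever $J$ meets $Z$, replace it by the middle third of a longest component of $J\setminus Z$.

By Lemma 7.1, $Z\cap W'$ is covered by $2d+1$ intervals of length $6\sigma_1$. So a replacement divides $|J|$ by at most $12n$, as long as $|J|\ge24n\sigma_1$. By the choice of $\sigma_1$, this holds through the first $2d+2$ replacements.

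Each replacement leaves behind a point of $Z\cap W'$ at distance at least $3\sigma_1$ from the new interval. By Lemma 7.1 again, there are at most $2d+1$ replacements. Hence $|J|\ge\sigma_1$ always, and $J$ lies in a gap. Let $k$ be its midpoint.

**Step 2:** *Local functions.* Assign a function $h$ to each chain of the stopped tree.

- If the chain is not a leaf, put $h=1_{u>k}$ when its last cube is regular, and $h=0$ otherwise.
- At a leaf whose parent cube is regular, use Lemma 7.2 with the parent's level and gap. Take $h_-$ if $O_+$ has measure zero in the last cube, and $h_+$ otherwise.
- At any other leaf, take the constant $0$ or $1$ by the same rule.

Put $w_W=\sum_{\text{leaves}}\omega\phi_Qh$. It has the required values on $O_\pm$ outside the busy cubes of size $r_{\min}$. By (6.2), their total volume tends to zero with $r_{\min}$.

Let $h^\uparrow$ be the function of the parent chain, with $h^\uparrow=0$ for chains of length one. Telescoping gives
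$$\nabla w_W=\sum_{\text{leaves}}\omega\phi_Q\nabla h+\sum_{\text{all chains}}\omega\,(h-h^\uparrow)\nabla\phi_Q.\tag{7.4}$$

**Step 3:** *The second sum in (7.4).* Suppose the parent cube is regular, and the chain is a leaf or ends at a regular cube. Then the term has $L^1$ norm at most $\omega r^d$ times a negligible quantity. For a leaf this is Lemma 7.2. Otherwise both levels lie in one gap of the parent, and (6.3) applies. These terms have a bounded sum over all windows.

The chains of length one contribute $C/\sigma$ in total. Every other term is at most $C\omega r^d$, and its last cube or the parent is mixed but not regular. By (6.4), the exceptional cubes contribute $O(1)$.

A cube is mixed for at most $\sigma^{-1}\operatorname{osc}_Qu$ windows. So by (6.2), the cubes of size greater than $r_0$ contribute at most $C\sigma^{-d}(\sigma r_0)^{-\varepsilon}$.

**Step 4:** *The first sum in (7.4).* Only leaves with a regular parent contribute, and each determines a node. Consider those with $\ell\le|I|<2\ell$, where $\ell\ge\sigma_1/2$ is dyadic.

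Split the windows into $C\ell/\sigma$ classes, so that distinct windows in a class are more than $4\ell$ apart. Within a class, the nodes are distinct and none descends from another. Indeed, leaves for one window do not extend each other, and gaps belonging to different windows are disjoint.

By Lemma 7.2 and Proposition 6.2, the total contribution is at most
$$C+C\sum_\ell\frac\ell\sigma\,\ell^{-d-\varepsilon}\sigma^{-C\varepsilon}\le C\sigma^{-d-C\varepsilon}.$$
All these bounds are independent of $r_{\min}$. Compactness in $BV$ as $r_{\min}\to0$ gives (7.3).

**Step 5:** *Arbitrary $m$ and $d$.* On intervals of length at least $\sigma_1$, replace $\Psi$ by the linear functional $\int_Ig+\Lambda(g(a)+g(b))$. Lemma 5.1 is then immediate. In Lemma 6.1 the sum is bounded, because $\nu$ has locally bounded mass. So Proposition 6.2 holds with the bound $C$.

The main term of (7.2) is now at most $C\ell^{-d-2}\Psi$. Steps 1–4 give (7.3) with right side $C\sigma^{-d-2}$, which is the last assertion of the theorem. ∎
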